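\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ALG}{\operatorname{ALG}}
\newcommand{\OPT}{\operatorname{OPT}_{\mathrm{on}}}
\newcommand{\DR}{\mathsf{DR}}
\newcommand{\GM}{\mathsf{GM}}
\newcommand{\cD}{\mathcal{D}}

\title{Online Stochastic Matching Against the Online Optimum:\\
An $e/(e+1)$-Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In edge-weighted online matching with known, time-varying arrival
distributions, no algorithm can guarantee more than half of the offline
optimum. Papadimitriou, Pollner, Saberi and Wajc (EC 2021) asked how closely
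a polynomial-time algorithm can approach the best \emph{online} algorithm
instead. A sequence of papers has raised the ratio from $0.51$ to $0.678$,
the last bound being due to Braverman, Derakhshan, Pollner, Saberi and Wajc
(SODA 2025). We obtain the ratio $e/(e+1)>0.731$. If every arriving vertex has
at most $d$ neighbors, the ratio improves to $1/(1+(1-1/d)^d)-\varepsilon$,
which is $0.8-\varepsilon$ for $d=2$.

The same guarantees hold with stochastic rewards, and when matched offline
vertices return after geometrically distributed delays.

Our approach resembles the work of Brubach, Sankararaman, Srinivasan and Xu
on I.I.D.\ arrivals: strengthen the matching LP, and then guide the online
decisions by a random $1/k$-integral solution that approximately retains the
added constraints. We impose one constraint for each set of offline vertices.
It says that the set is fully matched with probability at most $c$ times the
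product of its LP loads, where $c$ is the target ratio. The factor $c$ is
the source of the improvement. We show that it can be maintained without ever
discarding a free vertex.
\end{abstract}

\section{Introduction.}

Advertising and ride-hailing platforms assign a fixed supply to demand that
appears over time. The usual model is a bipartite graph with an
\emph{offline} side $U$, known at the start, and an \emph{online} side that is
revealed one vertex per round. An arriving vertex is either matched to a free
neighbor at once or lost. Each edge has a weight, and the goal is to maximize
the total weight of the matching. Platforms typically have demand forecasts,
and these forecasts vary with the time of day. We therefore assume that the
arrivals are independent and that each round has its own known distribution.

Against the offline optimum, the best possible ratio in this model is $1/2$
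\cite{AHL12,FGL15}. The matching upper bound already holds for one offline
vertex \cite{KS77}, although the best online policy is then easy to compute.
The offline benchmark thus says little about how much is lost by running a fast
algorithm. Papadimitriou, Pollner, Saberi and Wajc \cite{PPSW21} proposed to
compare with the best online policy, which is a dynamic program with
exponentially many states. They showed that its value is PSPACE-hard to
approximate within some constant factor, and gave a polynomial-time
$0.51$-approximation. Guarantees of this kind are now called \emph{philosopher
inequalities}. The ratio was subsequently raised to $0.526$ \cite{SW21}, to
$1-1/e$ \cite{BDL22}, to $0.652$ \cite{NSW25} and to $0.678$ \cite{BDPSW25}.
The last of these is the best bound that we know of. We prove the ratio
$e/(e+1)>0.731$. We do not determine the best possible constant.

Our algorithm resembles a method that Brubach, Sankararaman, Srinivasan and Xu
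\cite{BSSX20} developed for I.I.D.\ arrivals and the offline benchmark. They
tighten the matching LP with additional constraints, and then move randomly
from its solution to a point with coordinates in $\{0,1/k,\dots,1\}$. This
point splits into $k$ matchings that guide the online phase. The added
constraints are not enforced during the move, but they survive in expectation
and, approximately, with high probability. We work with an
exponential family of constraints on the joint distribution of the matched
vertices, and we make a similar random move in every round.

\section{Preliminaries and technical challenges.}

There are $n$ offline vertices $U$ and $T$ rounds. Round $t$ has an explicitly
given set $V_t$ of \emph{types}, and these sets are disjoint. In round $t$ at
most one vertex arrives. It has type $v\in V_t$ with probability $p_v>0$, where
$\sum_{v\in V_t}p_v\le1$, independently of the other rounds. A type $v$ has a
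neighborhood $N(v)\subseteq U$ and a weight $w_{uv}\ge0$ for each $u\in N(v)$.
The algorithm knows all of these data in advance. When $v$ arrives, the
algorithm matches it to a free $u\in N(v)$ and earns $w_{uv}$, or rejects it.

\medskip\noindent\textbf{Notation.} Let $d=\max_v|N(v)|$, so $1\le d\le n$. Put
\[
\theta_d=\Big(1-\frac1d\Big)^d,\qquad c_d=\frac1{1+\theta_d}.
\]
Thus $c_1=1$, $c_2=4/5$, $c_3=27/35$, and $c_d$ decreases to $e/(e+1)$.
We write $M\subseteq U$ for a set of matched offline vertices. Empty products
equal $1$.

\medskip\noindent\textbf{Approximation ratio.} Let $\OPT$ be the largest
expected weight achievable by an online algorithm with unlimited computation.
An online algorithm is an \emph{$\alpha$-approximation} if
$\E[\ALG]\ge\alpha\cdot\OPT$ on every instance.

\subsection{LP benchmark.}

We use the LP of \cite{PPSW21}; see also \cite{TT22}. It has a variable
$f_{uv}\ge0$ for each edge, and we set $f_{uv}=0$ for non-edges. The variable
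$y_{u,t}$ is the \emph{load} of $u$ at the start of round $t$, with $y_{u,1}=0$.
\begin{alignat}{2}
\text{maximize}\quad & \sum_{u,v} w_{uv}f_{uv} \notag\\
\text{subject to}\quad
& \sum_{u\in N(v)} f_{uv}\le p_v &\qquad& \forall v \label{lp:type}\\
& f_{uv}\le p_v\,(1-y_{u,t}) && \forall t,\ v\in V_t,\ u\in N(v)
  \label{lp:online}\\
& y_{u,t+1}=y_{u,t}+\sum_{v\in V_t}f_{uv} && \forall t,\ u\in U.
  \label{lp:load}
\end{alignat}
Constraint \eqref{lp:online} is the one that strengthens the ordinary matching
LP. Summing it over $v\in V_t$ shows by induction that $y_{u,t}\in[0,1]$.

\begin{lemma}[\cite{PPSW21}]\label{lem:lp}
The LP optimum is at least $\OPT$. Hence, if $f$ is an optimal solution, an
algorithm that matches each edge $(u,v)$ with probability at least
$\alpha f_{uv}$ is an $\alpha$-approximation.
\end{lemma}

\begin{proof}
Let $f_{uv}$ be the probability that an optimal online algorithm matches
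$(u,v)$. Then $y_{u,t}$ is the probability that $u$ is matched before round
$t$, and \eqref{lp:type} is clear. To match $(u,v)$ with $v\in V_t$, type $v$
must arrive and $u$ must be free at the start of round $t$. These two events
are independent, which gives \eqref{lp:online}. The second statement follows
by linearity of expectation.
\end{proof}

Fix an optimal solution, and write $y_t=(y_{u,t})_{u\in U}$. For $v\in V_t$,
define
\[
r_{uv}=\frac{f_{uv}}{p_v(1-y_{u,t})},\qquad
q_{u,t}=\sum_{v\in V_t}p_v\,r_{uv},
\]
with $r_{uv}=0$ if $y_{u,t}=1$. Both quantities lie in $[0,1]$, and
\begin{equation}\label{eq:rq}
\frac{f_{uv}}{p_v}=r_{uv}(1-y_{u,t}),\qquad
y_{u,t+1}=y_{u,t}+q_{u,t}(1-y_{u,t}).
\end{equation}

\subsection{Overview of the algorithm and contributions.}

In the algorithm of Braverman, Derakhshan and Molina Lovett \cite{BDL22}, each
free vertex $u$ proposes to the arriving type $v$ with probability $r_{uv}$.
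The danger is that the neighbors of $v$ tend to be matched at the same time.
The known analyses control this through product bounds of the form
\begin{equation}\label{eq:old}
\Pr[S\subseteq M]\le\prod_{u\in S}y_{u,t}.
\end{equation}
If $v$ has many neighbors whose remaining capacities $1-y_{u,t}$ are small and
sum to $1$, the right side is close to $1/e$. This leads to the ratio $1-1/e$.
The $0.678$-approximation \cite{BDPSW25} rescales the LP solution and
correlates the proposals. It maintains negative dependence by
\emph{discarding} some vertices that propose and lose.

A discarded vertex is still free. Indeed, an algorithm that matches every edge
with probability exactly $cf_{uv}$ matches $u$ with probability only
$c\,y_{u,t}$. The difficulty is to use this slack for sets. Keeping the losing
vertices can make the matched vertices positively correlated, so we cannot
count on a factor $c$ for each member of $S$. We show that one factor $c$ for
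the whole set can always be kept:
\begin{equation}\label{eq:new}
\Pr[S\subseteq M]\le c\prod_{u\in S}y_{u,t}
\qquad\text{for every nonempty }S\subseteq U.
\end{equation}
In the example above, some neighbor of $v$ is now free with probability at
least $1-c/e$. We need this to be at least $c$, which gives $c=e/(e+1)$.

Two lemmas turn this calculation into a proof. Lemma~\ref{lem:exist} shows
that, under \eqref{eq:new}, each edge of the next arrival can be matched with
probability exactly $cf_{uv}$, while never using it with conditional
probability above $r_{uv}$. Lemma~\ref{lem:keep} shows that every such step
preserves \eqref{eq:new}. The step depends on the distribution of $M$, which
may have exponential support. We therefore replace the distribution by an
average of $k$ guiding matchings. The constraints \eqref{eq:new} then continue
to hold up to a small error, although the algorithm never checks them.
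Table~\ref{tab:summary} lists the results.

\begin{table}[h]
\centering
\caption{Summary of Contributions}\label{tab:summary}
\medskip
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|c|c|}
\hline
Problem & Previous Work & This Paper\\ \hline
Edge-weighted (Section~\ref{sec:main}) & $0.678$ \cite{BDPSW25}
  & $e/(e+1)>0.731$\\ \hline
Vertex-weighted special case & $0.685$ \cite{BDPSW25}, $0.69$ \cite{CHS24}
  & $e/(e+1)$\\ \hline
At most two neighbors per type & $0.678$ \cite{BDPSW25}
  & $0.8-\varepsilon$\\ \hline
Stochastic rewards and returns (Section~\ref{sec:ext}) & ---
  & $e/(e+1)$\\ \hline
\end{tabular}
\end{table}

\subsection{Running time of the algorithm.}

The algorithm solves the LP once. It then computes one maximum flow for each
type, on a network with at most $k+d+2$ nodes, where
$k=O\big(n^2T^2(n+\log(T/\varepsilon))/\varepsilon^2\big)$. All capacities are
rationals of polynomial length. As usual, we assume that we can sample from an
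explicitly given rational distribution. We have not tried to optimize $k$.

\subsection{Dependent rounding $\DR[a]$.}

Let $S$ be a finite set and let $a\in[0,1]^S$. The dependent rounding of
Gandhi, Khuller, Parthasarathy and Srinivasan \cite{GKPS06}, applied to a star
(see also \cite{Sri01}), produces a random set $A=\DR[a]\subseteq S$ with three
properties.
\begin{enumerate}
\item \textbf{Marginals:} $\Pr[u\in A]=a_u$ for each $u\in S$.
\item \textbf{Size:} $|A|$ is always the floor or the ceiling of $\sum_u a_u$.
\item \textbf{Negative correlation:} for every $B\subseteq S$,
$\Pr[B\subseteq A]\le\prod_{u\in B}a_u$ and
$\Pr[B\cap A=\emptyset]\le\prod_{u\in B}(1-a_u)$.
\end{enumerate}

\begin{lemma}\label{lem:dr}
Let $A=\DR[a]$ and $y\in[0,1]^S$. Then
$\Pr[A\ne\emptyset]=\min\{1,\sum_u a_u\}$, and
\[
\E\prod_{u\in A}y_u\le\prod_{u\in S}\big(1-a_u(1-y_u)\big),\qquad
\E\prod_{u\in S\setminus A}y_u\le\prod_{u\in S}\big(y_u+a_u(1-y_u)\big).
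\]
\end{lemma}

\begin{proof}
If $\sum_u a_u\ge1$, then $A$ is never empty. Otherwise $|A|\le1$, so
$\Pr[A\neq\emptyset]=\E|A|=\sum_u a_u$. Next, write
\[
\prod_{u\in A}y_u=\prod_{u\in S}\big(y_u+(1-y_u)\one[u\notin A]\big).
\]
Expanding the right side gives a nonnegative combination of the indicators
$\one[B\cap A=\emptyset]$. By negative correlation, replacing each
$\one[u\notin A]$ by $1-a_u$ can only increase the expectation. This is the
first inequality. The second follows in the same way, with $\one[u\in A]$ in
place of $\one[u\notin A]$.
\end{proof}

\subsection{Related work.}

Karp, Vazirani and Vazirani \cite{KVV90} introduced online bipartite matching.
Feldman, Mehta, Mirrokni and Muthukrishnan \cite{FMMM09} first surpassed
$1-1/e$ for known I.I.D.\ arrivals, and \cite{BSSX20} belongs to the line of
work that followed. For non-identical distributions and vertex weights, Chen,
Huang and Sun \cite{CHS24} achieve $0.69$ against the offline optimum, and
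hence also against $\OPT$.

\medskip\noindent\textbf{Related work on the online benchmark.} Besides the
matching results cited above, approximations to the best online policy have
been studied for laminar constraints \cite{ANSS19}, for online vertices with
capacities \cite{BKPS24}, for combinatorial valuations \cite{STW26} and for
divisible items \cite{OSS26}.

\medskip\noindent\textbf{Related work on online rounding.} Naor, Srinivasan and
Wajc \cite{NSW25} round a fractional matching that is revealed online, with all
arrivals certain. For recent work on that problem and on related rounding
schemes, see \cite{HLRV26,HPYZ26}. In our setting the arrivals are themselves
random, and a rounding scheme must also handle the correlation that they
create.

\medskip\noindent\textbf{Other related work.} We borrow several standard tools.
Lowering acceptance probabilities to hit exact marginals is familiar from
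\cite{Ala14,EFGT22}. Hall-type conditions for contention resolution under a
correlated distribution appear in \cite{Dug20,NSW25}. Running dependent
rounding only in the analysis, in order to bound an expression of the form
$\E\min\{1,X\}$, is an idea of \cite{BDPSW25}. What is new here is the invariant
\eqref{eq:new} and the proof that it is preserved.

\section{Edge-weighted matching against the online optimum.}\label{sec:main}

Throughout this section, $c\in(0,1]$ is the target ratio.

\subsection{Warm-up: exact rounding in exponential time.}

We first ignore running time and show that the LP can be rounded with ratio
exactly $c_d$. The two lemmas in the analysis allow an error $\eta$, because
the final algorithm will need it.

\begin{definition}\label{def:rule}
Let $\cD$ be a distribution on subsets of $U$, and let $v$ be a type. A
\emph{rule} for $(\cD,v)$ consists of numbers $z_{uv}(M)$, for $u\in N(v)$ and
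$M$ in the support of $\cD$, such that
\begin{enumerate}[label=(R\arabic*)]
\item $0\le z_{uv}(M)\le r_{uv}\,\one[u\notin M]$;
\item $\sum_{u\in N(v)}z_{uv}(M)\le1$;
\item $\E_{M\sim\cD}[z_{uv}(M)]=c\,f_{uv}/p_v$.
\end{enumerate}
To \emph{follow} the rule from $M$ is to match $v$ to $u$ with probability
$z_{uv}(M)$, and to reject $v$ with the remaining probability.
\end{definition}

\begin{algorithm}[h]
\caption{$\GM_0$}
\begin{enumerate}[leftmargin=*,itemsep=0pt]
\item Solve the LP and set $c=c_d$.
\item At the start of round $t$, compute the distribution $\cD_t$ of the
algorithm's own matched set. Compute a rule for $(\cD_t,v)$ for each $v\in V_t$.
\item If a type $v$ arrives, follow its rule from the current matched set.
\end{enumerate}
\end{algorithm}

\subsubsection{Analysis of algorithm $\GM_0$.}

\begin{definition}\label{def:bal}
Let $y\in[0,1]^U$ and $\eta\ge0$. A distribution $\cD$ on subsets of $U$ is
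\emph{$(y,\eta)$-balanced} if $M\sim\cD$ satisfies
\begin{enumerate}[label=(B\arabic*)]
\item $\Pr[u\in M]\le c\,y_u+\eta$ for every $u\in U$;
\item $\Pr[S\subseteq M]\le c\prod_{u\in S}y_u+n\eta$ for every nonempty
$S\subseteq U$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:exist}
Suppose that $\cD$ is $(y_t,\eta)$-balanced and that
$c(1+\theta_d)+n\eta\le1$. Then a rule for $(\cD,v)$ exists for every
$v\in V_t$. It can be found by one maximum-flow computation.
\end{lemma}

\begin{proof}
Write $y_u=y_{u,t}$, $r_u=r_{uv}$ and $\mu_u=f_{uv}/p_v=r_u(1-y_u)$. Build a
network with a source, a sink, a node for each $M$ in the support of $\cD$, and
a node for each $u\in N(v)$. Its arcs are as follows:
\begin{itemize}[itemsep=0pt]
\item from the source to $M$, with capacity $\cD(M)$;
\item from $M$ to each $u\notin M$, with capacity $\cD(M)\,r_u$;
\item from $u$ to the sink, with capacity $c\mu_u$.
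\end{itemize}
A flow that saturates all arcs into the sink gives a rule: let $z_{uv}(M)$ be
the flow from $M$ to $u$ divided by $\cD(M)$. Consider the cuts in which
$S\subseteq N(v)$ is the set of offline nodes on the sink side. The cheapest of
them has capacity
$\sum_{u\in N(v)\setminus S}c\mu_u+\E\min\{1,\sum_{u\in S\setminus M}r_u\}$.
By the max-flow min-cut theorem, it suffices to prove for each $S$ that
\begin{equation}\label{eq:hall}
\E\min\Big\{1,\sum_{u\in S\setminus M}r_u\Big\}\ \ge\ c\mu,
\qquad\text{where }\mu=\sum_{u\in S}\mu_u .
\end{equation}
Note that $\mu\le1$ by \eqref{lp:type}.

Let $A=\DR[(r_u)_{u\in S}]$ be independent of $M$. For fixed $M$, the union
bound gives $\Pr[A\not\subseteq M]\le\min\{1,\sum_{u\in S\setminus M}r_u\}$.
So \eqref{eq:hall} follows once we show that $\Pr[A\subseteq M]\le1-c\mu$.

Put $\alpha=\Pr[A\ne\emptyset]$. Since $r_u\ge\mu_u$, Lemma~\ref{lem:dr} gives
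$\alpha\ge\mu$. We apply (B2) to each nonempty value of $A$ and obtain
\begin{align}
\Pr[A\subseteq M]
&\le(1-\alpha)+c\Big(\E\prod_{u\in A}y_u-(1-\alpha)\Big)+n\eta\,\alpha\notag\\
&=(1-c)-\alpha(1-c-n\eta)+c\,\E\prod_{u\in A}y_u. \label{eq:sub}
\end{align}
By Lemma~\ref{lem:dr}, the AM--GM inequality with $|S|\le d$, and the convexity
of $\mu\mapsto(1-\mu/d)^d$ on $[0,1]$,
\[
\E\prod_{u\in A}y_u\le\prod_{u\in S}(1-\mu_u)\le\Big(1-\frac\mu d\Big)^d
\le1-\mu+\mu\theta_d .
\]
The hypothesis implies $1-c-n\eta\ge0$, so we may replace $\alpha$ by $\mu$ in
\eqref{eq:sub}. This yields
\[
\Pr[A\subseteq M]\le1-\mu\,(1-n\eta-c\theta_d)\le1-c\mu. \qedhere
\]
\end{proof}

The next lemma is the main step. It uses two different bounds on the chance
that a vertex becomes matched: one conditional on the current state, and a
smaller one on average.

\begin{lemma}\label{lem:keep}
Let $M$ have a $(y,\eta)$-balanced distribution, and let $q\in[0,1]^U$. Suppose
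that the random set $M'\supseteq M$ satisfies $|M'\setminus M|\le1$ and, for
every $u\in U$,
\begin{equation}\label{eq:step}
\Pr[u\in M'\setminus M\mid M]\le q_u,\qquad
\Pr[u\in M'\setminus M]\le c\,q_u(1-y_u).
\end{equation}
Then the distribution of $M'$ is $(y',\eta)$-balanced, where
$y'_u=y_u+q_u(1-y_u)$.
\end{lemma}

\begin{proof}
We have $\Pr[u\in M']\le cy_u+\eta+cq_u(1-y_u)=cy'_u+\eta$, which is (B1).
To prove (B2), fix a nonempty set $S$. For $u\in S$, define
\[
m_0=\Pr[S\subseteq M],\qquad
m_u=\Pr[S\setminus M=\{u\}],\qquad
\pi_u=\Pr[S\setminus M=\{u\}\text{ and }u\in M'].
\]
At most one vertex is added to $M$. Together with \eqref{eq:step}, this gives
\begin{equation}\label{eq:pi}
\Pr[S\subseteq M']=m_0+\sum_{u\in S}\pi_u,\qquad
\pi_u\le q_um_u,\qquad \pi_u\le c\,q_u(1-y_u).
\end{equation}
Consider the following two cases.

\medskip\noindent\textbf{Case 1: $\sum_{u\in S}(1-q_u)\ge1$.}
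Let $A=\DR[(q_u)_{u\in S}]$ be independent of $M$. The event
$S\setminus A\subseteq M$ occurs if $S\subseteq M$. It also occurs if
$S\setminus M=\{u\}$ and $u\in A$. Hence
\[
\Pr[S\subseteq M']\le m_0+\sum_{u\in S}q_um_u\le\Pr[S\setminus A\subseteq M].
\]
Since $\sum_{u\in S}q_u\le|S|-1$, the size property shows that $S\setminus A$
is never empty. Thus (B2) applies to every value of $S\setminus A$, and
Lemma~\ref{lem:dr} gives
\[
\Pr[S\setminus A\subseteq M]\le c\,\E\prod_{u\in S\setminus A}y_u+n\eta
\le c\prod_{u\in S}y'_u+n\eta .
\]

\medskip\noindent\textbf{Case 2: $\sum_{u\in S}(1-q_u)<1$.}
Let $b_u=1-y'_u=(1-q_u)(1-y_u)$. Since
$1-\sum_{u\in S}b_u\le\prod_{u\in S}y'_u$, it is enough to prove
\begin{equation}\label{eq:goal}
\Pr[S\subseteq M']\le c\Big(1-\sum_{u\in S}b_u\Big)+n\eta .
\end{equation}
Put $h=m_0+\sum_{u\in S}m_u=\Pr[\,|S\setminus M|\le1\,]$. By \eqref{eq:pi},
\begin{equation}\label{eq:h}
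\Pr[S\subseteq M']=h-\sum_{u\in S}(m_u-\pi_u).
\end{equation}
If $|S\setminus M|\le1$ and $S\setminus M\neq\{u\}$, then $u\in M$. So
$h-m_u\le\Pr[u\in M]$, and (B1) gives
\begin{equation}\label{eq:m}
m_u\ge h-cy_u-\eta .
\end{equation}
\begin{itemize}
\item Suppose that $h\le c$. Using $\pi_u\le q_um_u$ and \eqref{eq:m},
\[
m_u-\pi_u\ge(1-q_u)(h-cy_u-\eta)=cb_u-(1-q_u)(c-h+\eta).
\]
Here $c-h+\eta\ge0$ and $\sum_{u\in S}(1-q_u)<1$. So \eqref{eq:h} is at most
\[
h-c\sum_{u\in S}b_u+(c-h+\eta)=c\Big(1-\sum_{u\in S}b_u\Big)+\eta .
\]
\item Suppose that $h>c$. Using $\pi_u\le cq_u(1-y_u)$ and \eqref{eq:m},
\[
m_u-\pi_u\ge h-cy'_u-\eta=(h-c)+cb_u-\eta .
\]
Since $1\le|S|\le n$, the quantity \eqref{eq:h} is at most
\[
h-(h-c)-c\sum_{u\in S}b_u+n\eta=c\Big(1-\sum_{u\in S}b_u\Big)+n\eta .
\]
\end{itemize}
In both situations \eqref{eq:goal} holds.
\end{proof}

\begin{lemma}\label{lem:round}
Let $\cD$ be $(y_t,\eta)$-balanced, and fix a rule for $(\cD,v)$ for each
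$v\in V_t$. Draw $M\sim\cD$, draw the arrival of round $t$ independently, and
follow its rule. Then each edge $(u,v)$ with $v\in V_t$ is matched with
probability $cf_{uv}$, and the new matched set has a $(y_{t+1},\eta)$-balanced
distribution.
\end{lemma}

\begin{proof}
By (R3), the edge is matched with probability $p_v\,\E[z_{uv}(M)]=cf_{uv}$.
Summing over $v\in V_t$ and using \eqref{eq:rq}, vertex $u$ is added with
probability $cq_{u,t}(1-y_{u,t})$. Given $M$, it is added with probability
$\sum_{v\in V_t}p_vz_{uv}(M)$, which is at most $q_{u,t}$ by (R1). At most one
vertex is added. Now apply Lemma~\ref{lem:keep} and \eqref{eq:rq}.
\end{proof}

\begin{theorem}\label{thm:warm}
Algorithm $\GM_0$ is well defined, and it matches every edge $(u,v)$ with
probability exactly $c_df_{uv}$.
\end{theorem}

\begin{proof}
The matched set is initially empty, so $\cD_1$ is $(y_1,0)$-balanced. Suppose
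that $\cD_t$ is $(y_t,0)$-balanced. Since $c_d(1+\theta_d)=1$, the rules of
round $t$ exist by Lemma~\ref{lem:exist}. By Lemma~\ref{lem:round}, they give
the claimed probabilities, and $\cD_{t+1}$ is $(y_{t+1},0)$-balanced.
\end{proof}

\subsection{Final algorithm: $e/(e+1)$-approximation in polynomial time.}

We now replace $\cD_t$ by the empirical distribution of $k$ matchings, which we
call \emph{guides}. Their average is a vector with coordinates in
$\{0,1/k,\dots,1\}$. In each round the rules extend this vector fractionally,
and one independent random step per guide makes it $1/k$-integral again. One
guide receives the real arrivals, and the others receive simulated ones. For
$\varepsilon\in(0,1)$, set
\[
c=\Big(1-\frac\varepsilon2\Big)c_d,\qquad
\xi=\frac{\varepsilon}{2nT},\qquad
k=\Big\lceil\frac{n+\ln(2T/\varepsilon)}{2\xi^2}\Big\rceil .
\]

\begin{algorithm}[h]
\caption{$\GM[\varepsilon]$}
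\begin{enumerate}[leftmargin=*,itemsep=0pt]
\item Solve the LP. Start with $k$ empty guides, and choose
$i^*\in\{1,\dots,k\}$ uniformly at random.
\item At the start of round $t$, let $\widehat\cD_t$ be the distribution of the
matched set of a uniformly random guide. Compute a rule for
$(\widehat\cD_t,v)$ for each $v\in V_t$, without reference to $i^*$. If some
rule does not exist, freeze the guides and reject all remaining arrivals.
\item Give guide $i^*$ the real arrival of round $t$. Give each other guide an
independent sample from the same distribution.
\item Each guide follows the rule for its arrival from its own matched set,
using independent coins. Make the same decision as guide $i^*$.
\end{enumerate}
\end{algorithm}

\subsubsection{Analysis of algorithm $\GM$.}

Let $\mathcal B_t$ be the event that $\widehat\cD_s$ is
$(y_s,(s-1)\xi)$-balanced for every $s\le t$.

\begin{lemma}\label{lem:conc}
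For each $t\le T$, on the event $\mathcal B_t$ all rules of rounds $1,\dots,t$
exist. Moreover, $\Pr[\mathcal B_T]\ge1-\varepsilon/2$.
\end{lemma}

\begin{proof}
For $s\le T$ we have
$c(1+\theta_d)+n(s-1)\xi\le(1-\varepsilon/2)+\varepsilon/2=1$. So the first
statement follows from Lemma~\ref{lem:exist}.

The event $\mathcal B_1$ always holds. Condition on a history of the guides, up
to the start of round $t$, in which $\mathcal B_t$ holds. Let $\cD'$ be the
distribution obtained from $\widehat\cD_t$ by the experiment in
Lemma~\ref{lem:round}. That lemma shows that $\cD'$ is
$(y_{t+1},(t-1)\xi)$-balanced.

Fix a nonempty set $S$. The guides move independently. Hence
$\Pr_{M\sim\widehat\cD_{t+1}}[S\subseteq M]$ is an average of $k$ independent
indicators, and its expectation is $\Pr_{M\sim\cD'}[S\subseteq M]$. By
Hoeffding's inequality, it exceeds this expectation by more than $\xi$ with
probability at most $\exp(-2k\xi^2)$. If this happens for no $S$, then
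$\widehat\cD_{t+1}$ is $(y_{t+1},t\xi)$-balanced. A union bound over the sets
and rounds gives
\[
\Pr[\neg\mathcal B_T]\le T\,2^n\exp(-2k\xi^2)\le\varepsilon/2 . \qedhere
\]
\end{proof}

\begin{theorem}\label{thm:main}
For edge-weighted online stochastic matching with known independent arrivals,
$\GM[\varepsilon]$ is a $(1-\varepsilon)c_d$-approximation to the optimal online
algorithm. Its running time is polynomial in the input size and
$1/\varepsilon$. With $\varepsilon=1/(11n)$, it is a polynomial-time
$e/(e+1)$-approximation on every instance.
\end{theorem}

\begin{proof}
Real and simulated arrivals have the same distribution. So the joint evolution
of the $k$ guides has the same law for every value of $i^*$, and is therefore
independent of $i^*$. It follows that the probability that the algorithm
matches $(u,v)$ equals the expected fraction of guides that contain $(u,v)$.

Let $v\in V_t$. Given any history in $\mathcal B_t$, this expected fraction is
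$cf_{uv}$ by Lemmas~\ref{lem:round} and~\ref{lem:conc}. Thus the algorithm
matches $(u,v)$ with probability at least
\[
\Pr[\mathcal B_t]\cdot cf_{uv}\ge(1-\varepsilon/2)^2c_df_{uv}
\ge(1-\varepsilon)c_df_{uv}.
\]
Lemma~\ref{lem:lp} gives the ratio. The support of $\widehat\cD_t$ has size at
most $k$, so each rule is found in polynomial time.

For the last statement, $d\le n$ implies
\[
\theta_d\le\exp\Big(-1-\frac1{2n}\Big)\le\frac1e\Big(1-\frac3{8n}\Big)
\le\frac1e-\frac1{8n}.
\]
Since $(1+1/e)/11<1/8$, we get $1+\theta_d\le(1+1/e)(1-1/(11n))$. With
$\varepsilon=1/(11n)$, this says that $(1-\varepsilon)c_d\ge e/(e+1)$.
\end{proof}

\subsection{Tightness of the analysis.}

Our analysis allows any rule satisfying (R1)--(R3). At that level of
generality, the constant $c_d$ cannot be increased.

\begin{proposition}\label{prop:tight}
Let $d\ge2$ and $c_d<c\le1$. There are an instance, an optimal LP solution and
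a choice of rules for which $\GM_0$, run with parameter $c$, reaches a round
where no rule exists.
\end{proposition}

\begin{proof}
Let $U=\{u_1,\dots,u_d\}$ and $p=1-1/d$, and give all edges weight $1$. In
round $t\le d$, a type adjacent only to $u_t$ arrives with probability $p$. In
round $d+1$, a type adjacent to all of $U$ arrives with probability $1$. Put
$f=p$ on the first $d$ edges and $f=1/d$ on the others. This solution is
feasible. It is optimal because \eqref{lp:type} is tight for every type, and it
has $r=1$ on every edge.

In round $t\le d$, let $\beta_t=\Pr[M\ne\emptyset]$ at the start of the round.
Accept the arrival with probability $1$ if $M\ne\emptyset$, and with
probability $(c-\beta_t)/(1-\beta_t)$ otherwise. We have $\beta_1=0$ and
$\beta_{t+1}=\beta_t+p(c-\beta_t)$, so $\beta_t<c$ and this is a rule. After
$d$ rounds, all of $U$ is matched with probability $cp^d=c\theta_d$. A rule for
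the last type would require $c\le1-c\theta_d$, that is, $c\le c_d$.
\end{proof}

\section{Stochastic rewards and returning offline vertices.}\label{sec:ext}

We generalize the model in two ways. First, each edge has a success probability
$s_{uv}\in[0,1]$. The algorithm may \emph{probe} one edge from the arriving
vertex to a free neighbor. The probe succeeds independently with probability
$s_{uv}$, in which case $u$ becomes occupied and the algorithm earns $w_{uv}$.
Otherwise $u$ stays free and the arriving vertex leaves. Second, at the end of
every round, each occupied vertex $u$ independently becomes free again with
probability $\rho_u\in[0,1]$. The benchmark is the best online algorithm in this
model. Taking $s\equiv1$ and $\rho\equiv0$ recovers Section~\ref{sec:main}.

In the LP, $f_{uv}$ now stands for the probability of a probe. We maximize
$\sum_{u,v}w_{uv}s_{uv}f_{uv}$, keep \eqref{lp:type} and \eqref{lp:online}, and
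replace \eqref{lp:load} by
\[
y_{u,t+1}=(1-\rho_u)\Big(y_{u,t}+\sum_{v\in V_t}s_{uv}f_{uv}\Big).
\]
The algorithm is $\GM[\varepsilon]$ with $M$ read as the set of occupied
vertices and $z_{uv}(M)$ read as a probing probability. Probe outcomes and
returns are observed for guide $i^*$ and simulated independently for the other
guides.

\begin{theorem}\label{thm:ext}
All guarantees of Theorem~\ref{thm:main} hold with stochastic rewards and
returning offline vertices.
\end{theorem}

\begin{proof}
For any online algorithm, let $f_{uv}$ be the probability that it probes
$(u,v)$. Then $y_{u,t}$ is the probability that $u$ is occupied at the start of
round $t$, and the expected reward is the LP objective. So Lemma~\ref{lem:lp}
holds with probes in place of matches. As before, every feasible solution has
$y_{u,t}\in[0,1]$. We define $r_{uv}$ as before, and Lemma~\ref{lem:exist} is
unchanged.

It remains to check Lemma~\ref{lem:round}. By (R3), each edge is probed with
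probability $cf_{uv}$. Put $q_u=\sum_{v\in V_t}p_vs_{uv}r_{uv}\in[0,1]$. Given
$M$, vertex $u$ becomes occupied with probability at most $q_u$. Its
unconditional probability of becoming occupied is
$c\sum_{v\in V_t}s_{uv}f_{uv}=cq_u(1-y_{u,t})$. At most one vertex becomes
occupied. By Lemma~\ref{lem:keep}, the occupied set just before the returns is
$(y',\eta)$-balanced, where $y'_u=y_{u,t}+\sum_{v\in V_t}s_{uv}f_{uv}$.

The returns multiply $\Pr[S\subseteq M]$ by $\prod_{u\in S}(1-\rho_u)$. They
multiply $\prod_{u\in S}y'_u$ by the same factor, and this factor is at most
$1$. So the occupied set at the start of round $t+1$ is
$(y_{t+1},\eta)$-balanced. The guides still move independently, and the proofs
of Lemma~\ref{lem:conc} and Theorem~\ref{thm:main} now apply with probes in
place of matches.
\end{proof}

\section{Conclusion and future directions.}

We raised the approximation ratio against the optimal online algorithm from
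$0.678$ to $e/(e+1)$ for edge-weighted bipartite matching, and extended the
guarantee to stochastic rewards and geometric returns. The gain comes from a
single factor $c$ in a product bound, which holds even though the matched
vertices may be positively correlated.

The best achievable ratio remains open. The LP used here cannot certify more
than $6/7$, even for $d=2$. To see this, take two offline vertices. In round $1$
an edge of weight $1/2$ to the first arrives with probability $1/2$. In round
$2$ an edge of weight $1$ to the second arrives with probability $1/2$. In
round $3$ a vertex with edges of weight $1$ to both arrives for certain. The LP
has value $7/4$, while $\OPT=3/2$.

Proposition~\ref{prop:tight} suggests one way forward. Its rule places every
rejection in the state where all vertices are free, which is a poor choice.
Requiring a minimum acceptance rate in every state would exclude that rule, but
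we do not know an invariant that exploits this requirement. It would also be
interesting to allow general return times, and online vertices that take
several neighbors at once.

\end{document}
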